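\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Complex hypercontractivity and Weissler's conjecture]{On complex hypercontractivity in certain Dunkl settings and Weissler's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47D07 (primary), 42C05, 42C10, 39B62 (secondary)}
\keywords{Complex hypercontractivity, Hamming cube, two-point inequality, Dunkl Laplacian, Bessel operator, Ornstein-Uhlenbeck semigroup}

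\begin{abstract}
We find all complex times at which the Dunkl Ornstein-Uhlenbeck semigroup associated with the group $\mathbb{Z}_2^n$ is a contraction from $L^p$ into $L^q$, for exponents $p\le q$ lying on the same side of $2$ and multiplicities at least $1/2$. The answer does not depend on the multiplicities. Letting them tend to infinity, we settle the remaining cases of Weissler's 1979 conjecture on complex hypercontractivity on the Hamming cube.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CS} Castro and Szarek analyzed the Dunkl Laplacian for the group $\mathbb{Z}_2^n$ by splitting functions according to their parity in each variable. On the even part this Laplacian acts as a Bessel operator of order $\lambda$. On the odd part, divided by $x$, it acts as a Bessel operator of order $\lambda+1$. The Bessel kernels are in turn averages of functions of $x^2+y^2+2xys$ against measures of the form $(1-s^2)^{\nu-1}ds$. In \cite{CS} these facts lead to Calder\'on-Zygmund estimates. Here we use them for a different purpose, the computation of exact operator norms.

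For $\lambda\in[0,\infty)^n$ let $\gamma_\lambda$ be the probability measure on $\R^n$ proportional to
$$
\prod_{j=1}^n|x_j|^{2\lambda_j}e^{-x_j^2/2}\,dx .
$$
With $\sigma_j$ denoting the change of sign of the $j$th coordinate, the Dunkl operators and the Dunkl Ornstein-Uhlenbeck operator are
$$
T_jf(x)=\partial_{x_j}f(x)+\lambda_j\frac{f(x)-f(\sigma_jx)}{x_j},
\qquad
N_\lambda=\sum_{j=1}^n\big(x_j\partial_{x_j}-T_j^2\big);
$$
see \cite{Ros,NRS} and the survey \cite{RV}. The spectrum of $N_\lambda$ consists of the nonnegative integers, so the semigroup $e^{-tN_\lambda}$ at complex times can be written as $z^{N_\lambda}$. For $\lambda=0$ this is the classical Ornstein-Uhlenbeck semigroup. As the $\lambda_j$ tend to infinity, a rescaling of $\gamma_\lambda$ converges to the uniform measure on the Hamming cube $\{-1,1\}^n$. The corresponding operator there is the noise operator
$$
z^{N_\infty}\Big(\sum_{S\subset\{1,\dots,n\}}a_S\prod_{j\in S}x_j\Big)=\sum_{S}z^{|S|}a_S\prod_{j\in S}x_j .
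$$

We ask when these operators are contractions from $L^p$ into $L^q$, $p\le q$. Testing on functions close to a constant shows that $z$ must belong to
\begin{equation}\label{region}
E_{p,q}=\big\{z\in\C:\ |p-2-(q-2)z^2|\le p-q|z|^2\big\}.
\end{equation}
For real $z$ this condition is also sufficient, on the cube and in the Gaussian case, by the theorems of Bonami \cite{Bo}, Nelson \cite{Ne} and Gross \cite{Gr}. Beckner \cite{Be} treated $z=i\sqrt{p-1}$, $q=p'$, on the cube and deduced the sharp Hausdorff-Young inequality. Weissler \cite{We} proved sufficiency on the cube for all exponents outside the two ranges
\begin{equation}\label{gap}
2<p\le q<3,\qquad 3/2<p\le q<2,
\end{equation}
and conjectured that these are no exception. The Gaussian case was completed by Epperson \cite{Ep}, with other proofs by Lieb \cite{Li} and Janson \cite{Ja}, but these arguments do not give the stronger inequality on the cube. Ivanisvili and Nazarov \cite{IN} proved the conjecture for $p=q$; see \cite{EI} for applications of that case. As far as we know, the case $p<q$ of \eqref{gap} has remained open.

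Our main result, Theorem~\ref{thm:main}, says that $z\in E_{p,q}$ is sufficient in the Dunkl setting whenever $p,q$ lie on the same side of $2$ and all $\lambda_j\ge1/2$. This covers both ranges \eqref{gap}, and a passage to the limit gives Weissler's conjecture in full, see Theorem~\ref{thm:W}.

The proof has two parts. First we combine the two Bessel components of a function into a single $2\times2$ matrix. The Dunkl Laplacian then becomes a differential operator, and averaging against $(1-s^2)^{\lambda-1}ds$ provides a substitute for a pair of independent Gaussian vectors in dimension $2\lambda+1$. This allows us to run Janson's monotonicity argument \cite{Ja} in a Schatten norm, which handles $p=q$. Then we show that every boundary point of $E_{p,q}$, $2<p<q$, can be reached from $E_{p,p}$ along an explicit curve $r\mapsto z_r$. Along this curve $\|z_r^{N_\lambda}f\|_r$ decreases, by the ordinary logarithmic Sobolev inequality.

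Section~\ref{sec:main} contains the statements of the theorems, their reduction to three one-dimensional propositions, and comments on the scope and origin of the arguments. In Section~\ref{sec:ent} we prove the logarithmic Sobolev inequality. The two norm estimates are proved in Section~\ref{sec:norm}.

\textbf{Notation.}
We write $\|\cdot\|_p$ for the norm in $L^p$ of the probability measure under consideration, $p'=p/(p-1)$, and
$\Ent(h)=\int h\log h-\int h\cdot\log\int h$. For $r>1$ and $w\in\C$ we set
\begin{align*}
B_r(w)&=r|w|^2+(r-2)w^2,\\
Q_r(w)&=\tfrac12\re B_r(w)=(r-1)(\re w)^2+(\im w)^2 .
\end{align*}
Thus
\begin{equation}\label{Qform}
z\in E_{p,q}\quad\Longleftrightarrow\quad Q_q(zw)\le Q_p(w)\ \text{ for all } w\in\C .
\end{equation}
For $w\in\C^3$ we put $w\cdot w=w_1^2+w_2^2+w_3^2$. The relation $X\lesssim Y$ means $X\le CY$ with a constant $C$ independent of the running variables.

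\section{Preliminaries and main results}\label{sec:main}

In dimension one we drop the indices and write $T$, $\sigma$, $N$. Then
\begin{equation}\label{defN}
Nf=-f''-\Big(\frac{2\lambda}{x}-x\Big)f'+\lambda\,\frac{f-\sigma f}{x^2},\qquad \sigma f(x)=f(-x).
\end{equation}
The operator $T^2$ lowers degrees by two, so $e^{-\tau T^2/2}$ is defined on polynomials for every $\tau\in\C$. The generalized Hermite polynomials $H_m=e^{-T^2/2}x^m$ are orthogonal in $L^2(\gamma_\lambda)$ and satisfy $NH_m=mH_m$, see \cite{Ros}. In particular $H_0=1$ and $H_1=x$. We define $z^N$ on polynomials by $z^NH_m=z^mH_m$. In dimension $n$, $z^{N_\lambda}$ is the tensor product of the one-dimensional operators. All polynomials have complex coefficients, and they are dense in $L^p(\gamma_\lambda)$ for $p<\infty$.

\begin{thm}\label{thm:main}
Let $\lambda\in[1/2,\infty)^n$ and $z\in\C$. Assume that $1<p\le q\le2$ or $2\le p\le q<\infty$. Then $z^{N_\lambda}$ extends to a contraction from $L^p(\gamma_\lambda)$ into $L^q(\gamma_\lambda)$ if and only if $z\in E_{p,q}$.
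\end{thm}

\begin{thm}[Weissler's conjecture]\label{thm:W}
Let $1<p\le q<\infty$ and $z\in\C$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $z\in E_{p,q}$.
\item[(b)] For all $a,b\in\C$,
$$
\Big(\frac{|a+zb|^q+|a-zb|^q}{2}\Big)^{1/q}\le\Big(\frac{|a+b|^p+|a-b|^p}{2}\Big)^{1/p}.
$$
\item[(c)] $z^{N_\infty}\colon L^p(\{-1,1\}^n)\to L^q(\{-1,1\}^n)$ is a contraction for every $n$.
\item[(d)] The norms of the operators in \emph{(c)} are bounded uniformly in $n$.
\end{itemize}
\end{thm}

Both theorems reduce to the following one-dimensional statement.

\begin{thm}\label{thm:one}
Let $\lambda\ge1/2$, $2<p\le q<\infty$ and $z\in E_{p,q}$. Then $\|z^Nf\|_q\le\|f\|_p$ for every polynomial $f$ on $\R$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:W}, given Theorem \ref{thm:one}]
For $\gamma_\lambda$ as well as on the cube,
$$
\|1+\varepsilon wx_1\|_r=1+\tfrac12\varepsilon^2Q_r(w)\|x_1\|_2^2+o(\varepsilon^2),\qquad \varepsilon\to0 .
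$$
By \eqref{Qform}, contractivity therefore implies $z\in E_{p,q}$.

Since $p\le q$, Minkowski's integral inequality shows that a tensor product of contractions from $L^p$ into $L^q$ is a contraction, see \cite{Be}. So in Theorem~\ref{thm:main} we may take $n=1$, and in Theorem~\ref{thm:W} conditions (b) and (c) are equivalent. Product functions show that the norm on $\{-1,1\}^n$ is at least the $n$th power of the norm on $\{-1,1\}$. Hence (c) and (d) are equivalent too.

If $2<p\le q$, then $E_{2,q}\subset E_{p,q}$ because $Q_2\le Q_p$. Letting $p\downarrow2$ extends Theorem~\ref{thm:one} to $p=2<q$, and the case $p=q=2$ is clear. Next, $Q_{r'}$ is the quadratic form on $\C=\R^2$ dual to $Q_r$. Thus $z\in E_{p,q}$ if and only if $\bar z\in E_{q',p'}$. Since $\bar z^N$ is the adjoint of $z^N$, the case $q\le2$ follows by duality. This proves Theorem~\ref{thm:main}.

It remains to show that (a) implies (b). Under $\gamma_\lambda$ the variable $X=x/\sqrt{2\lambda+1}$ is symmetric, and
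$$
\int X^{2k}\,d\gamma_\lambda=\prod_{j=0}^{k-1}\Big(1+\frac{2j}{2\lambda+1}\Big)\longrightarrow1,\qquad \lambda\to\infty .
$$
So $X$ converges in law to a uniform random sign, and all its moments stay bounded. If $p,q$ are on the same side of $2$, we apply Theorem~\ref{thm:main} to $f=a+bX$, for which $z^Nf=a+zbX$, and let $\lambda\to\infty$.

For $p\le2\le q$ we recall the argument of \cite{Be,We}. By homogeneity and continuity assume $a=1$. For real $t$, Bonami's inequality \cite{Bo} on $\{-1,1\}$ gives $\|1+tx\|_q^2\le1+(q-1)t^2$ and $\|1+tx\|_p^2\ge1+(p-1)t^2$. The triangle inequality in $L^{q/2}$ and its reverse in $L^{p/2}$ now yield
\begin{align*}
\|1+zbx\|_q^2&\le\|1+x\re(zb)\|_q^2+(\im(zb))^2\le1+Q_q(zb)\\
&\le1+Q_p(b)\le\|1+x\re b\|_p^2+(\im b)^2\le\|1+bx\|_p^2 .\qedhere
\end{align*}
\end{proof}

From now on $n=1$ and $\lambda\ge1/2$. For $f,g\in C^1(\R)$ which together with their derivatives grow at most polynomially, put
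\begin{equation}\label{form}
\E(f,g)=\int f'\,\overline{g'}\,d\gamma_\lambda+\frac\lambda2\int\frac{(f-\sigma f)\overline{(g-\sigma g)}}{x^2}\,d\gamma_\lambda .
\end{equation}
If $f$ is a polynomial, then $\E(f,g)=\int Nf\cdot\bar g\,d\gamma_\lambda$ by \eqref{defN} and integration by parts. Theorem~\ref{thm:one} rests on three propositions, the first of which is used to prove the third.

\begin{pro}\label{pro:LS}
For real $f$ in the class just described, $\Ent(f^2)\le2\E(f,f)$.
\end{pro}

\begin{pro}\label{pro:diag}
If $2<p<\infty$ and $z\in E_{p,p}$, then $\|z^Nf\|_p\le\|f\|_p$ for every polynomial $f$.
\end{pro}

\begin{pro}\label{pro:off}
Let $2<p<q<\infty$ and assume that
\begin{equation}\label{bdry}
|p-2-(q-2)z^2|=p-q|z|^2 .
\end{equation}
Then there is $z_*\in E_{p,p}$ such that $\|z^Nf\|_q\le\|z_*^Nf\|_p$ for every polynomial $f$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{thm:one}]
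The case $p=q$ is Proposition~\ref{pro:diag}, so let $p<q$. The set $E_{p,q}$ is compact and contains $0$. Moving along a ray from the origin, we can write $z=tz_0$ with $0\le t\le1$ and $z_0$ satisfying \eqref{bdry}. Since $t\in E_{p,p}$, Propositions~\ref{pro:off} and \ref{pro:diag} give
$\|z^Nf\|_q\le\|z_*^Nt^Nf\|_p\le\|f\|_p$.
\end{proof}

We close the section with comments on the sources of the arguments. The flow used for Proposition~\ref{pro:diag} is Janson's \cite{Ja}, transferred to matrices and to fractional dimension. For integer $2\lambda+1$ our matrix model is the familiar realization of $T$ by a Dirac operator, which is closely related to Green's representation of parabosons \cite{Green}. Schatten norms on Clifford algebras were used for real hypercontractivity by Carlen and Lieb \cite{CL}.

In Proposition~\ref{pro:off} we differentiate norms as Gross \cite{Gr} does, and we use a complex Stroock-Varopoulos inequality in the spirit of \cite{LP}. The new point there is the curve constructed in Lemma~\ref{lem:path}. Logarithmic Sobolev inequalities for Dunkl operators have been studied before, see \cite{Ve}. We claim no priority for Proposition~\ref{pro:LS}, but we need the exact constant and so include a proof, based on Rothaus' method of extremal functions \cite{Rot}.

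\begin{rem}\rm
The proof of Proposition~\ref{pro:off} applies directly on $\{-1,1\}$. A reader interested only in Theorem~\ref{thm:W} may therefore replace Proposition~\ref{pro:LS} by the two-point logarithmic Sobolev inequality of \cite{Gr}, and Proposition~\ref{pro:diag} by the theorem of \cite{IN}. The proof given here does not use \cite{IN}.
\end{rem}

\begin{rem}\rm
While Theorem~\ref{thm:W} is complete, Theorem~\ref{thm:main} leaves two cases untreated. One is $0<\lambda_j<1/2$, where the coefficient $2\lambda-1$ in \eqref{defD} below is negative. The other is $p<2<q$, which contains the sharp Hausdorff-Young inequality for the Dunkl transform.
\end{rem}

\section{Entropy estimate in $L^2(d\gamma_\lambda)$}\label{sec:ent}

We first work on a bounded interval and with a subcritical constant. Fix $R>0$ and $0<\theta<1$, and let $\mu(x)=|x|^{2\lambda}e^{-x^2/2}$. Let $\gamma$ be the probability measure on $[-R,R]$ proportional to $\mu\,dx$, and define $\E_R$ and $\Ent_R$ with $\gamma$ in place of $\gamma_\lambda$. Let $\mathcal H$ be the Hilbert space of real functions which are locally absolutely continuous on $[-R,R]\setminus\{0\}$ and satisfy
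$$
\|f\|_{\mathcal H}^2=\int f^2\,d\gamma+\E_R(f,f)<\infty .
$$
Consider the functional
$$
\Lambda(f)=\E_R(f,f)-\frac\theta2\Ent_R(f^2).
$$

\begin{lem}\label{lem:ext}
The functional $\Lambda$ attains its minimum on $\{f\in\mathcal H:\int f^2d\gamma=1\}$. A positive multiple $f$ of some minimizer is strictly positive and $C^1$ on $[-R,R]$, is smooth away from $0$, and satisfies
\begin{equation}\label{EL}
Nf=\theta f\log f\quad\text{on }[-R,R]\setminus\{0\},\qquad f'(\pm R)=0 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Existence.} Since $\lambda\ge1/2$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{ptw}
|f(x)|\lesssim\|f\|_{\mathcal H}\Big(1+\int_{|x|}^R\frac{dt}{\mu(t)}\Big)^{1/2}\lesssim\|f\|_{\mathcal H}\,|x|^{1/4-\lambda}.
\end{equation}
With $\delta=1/(2\lambda)$ this implies $|f|^{2+\delta}\mu\lesssim\|f\|_{\mathcal H}^{2+\delta}$. If $\int f^2d\gamma=1$, Jensen's inequality shows that
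$$
\Ent_R(f^2)\le\frac2\delta\log\int|f|^{2+\delta}d\gamma\lesssim1+\log\|f\|_{\mathcal H}.
$$
Hence a minimizing sequence is bounded in $\mathcal H$. A subsequence converges weakly in $\mathcal H$ and pointwise away from $0$. By \eqref{ptw} and dominated convergence, the constraint and the entropy pass to the limit. So the limit $f$ is a minimizer. Replacing $f$ by $|f|$, we may assume $f\ge0$.

The Euler-Lagrange equation reads $Nf=\theta f\log f+cf$ away from $0$, with $f'(\pm R)=0$. In particular $f$ is $C^2$ away from $0$. Multiplying $f$ by a positive constant removes $c$.

\emph{Positivity away from $0$.} Suppose that $f(x_0)=0$ with $x_0\ne0$. Then $f'(x_0)=0$ and $f''(x_0)\ge0$, also when $|x_0|=R$. Now \eqref{EL} forces $f(-x_0)=0$, and then $f'(-x_0)=0$. The pair $(f,\sigma f)$ solves a second order system on $(0,R]$ with zero Cauchy data at $|x_0|$. The function $t\log|t|$ satisfies Osgood's uniqueness condition, so $f\equiv0$, which is impossible. Thus $f$ is positive, and therefore smooth, away from $0$.

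\emph{The origin.} Let $F=\theta f\log f$, and denote even and odd parts by the subscripts $e$ and $o$. Write $f_o=xh$. On $(0,R]$ equation \eqref{EL} splits into two Bessel-type equations,
\begin{equation}\label{split}
(\mu f_e')'=-\mu F_e,\qquad (x^2\mu h')'=x\mu\,(f_o-F_o).
\end{equation}
By \eqref{ptw}, the bound $f+|F|\lesssim|x|^{-a}$ holds with $a=\lambda$. So the right-hand sides in \eqref{split} are integrable, and $\mu f_e'$ and $x^2\mu h'$ have limits at $0$. Both limits vanish, because $f_e'$ and $xh'=f_o'-f_o/x$ belong to $L^2(\mu\,dx)$, while $1/\mu$ is not integrable at $0$.

Integrating \eqref{split}, we see that a bound $f+|F|\lesssim|x|^{-a}$ with $0\le a\le\lambda$ implies $|f_e'|+|xh'|\lesssim x^{1-a}$. This gives $f\lesssim1+|x|^{3/2-a}$, and so the original bound holds with $\max(a-1,0)$ in place of $a$. After finitely many steps we find that $f$ is bounded. One more integration gives
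\begin{equation}\label{near0}
|f_e'(x)|+|xh'(x)|\lesssim x\sup_{0<|t|\le x}\big(f(t)+|F(t)|\big).
\end{equation}
Therefore $f$ extends to a $C^1$ function on $[-R,R]$, with $f'(0)=h(0^+)$.

Finally, suppose that $f(0)=0$. Then $h(0^+)=0$, since $f\ge0$. By \eqref{near0} the function $m(x)=\max_{|t|\le x}f(t)$ satisfies $m(x)\lesssim\int_0^xm(1+|\log m|)\,dt$ for small $x$. Osgood's lemma gives $m=0$ near $0$, contradicting the previous step.
\end{proof}

\begin{lem}\label{lem:const}
The function $f$ from Lemma~\ref{lem:ext} is constant.
\end{lem}

\begin{proof}
For $0<x\le R$ let $v_\pm(x)=\log f(\pm x)$ and $w_\pm=v_\pm'$, and put
$$
D=v_+-v_-,\qquad P=e^{v_++v_-}\mu,\qquad C=\cosh D,\qquad S=\sinh D,\qquad U=\tanh\frac D2 .
$$
Note that $U=S/(C+1)$, $US=C-1$ and $U'=D'/(C+1)$. Define $\alpha,\beta$ by $xw_\pm=\beta\pm\alpha$. Then $xD'=2\alpha$ and $xP'/P=2\beta+2\lambda-x^2$. Equation \eqref{EL} becomes
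\begin{equation}\label{veq}
w_\pm'+w_\pm^2+\Big(\frac{2\lambda}x-x\Big)w_\pm-\lambda\,\frac{1-e^{\mp D}}{x^2}=-\theta v_\pm .
\end{equation}
We shall show that $W=W_1-2\lambda W_2$ is nondecreasing, where
$$
W_1=P\sum_\pm e^{\pm D}w_\pm w_\pm',\qquad
W_2=P\Big(\frac{C-1}{x^3}-\frac{UD'}{x^2}\Big).
$$

Differentiating \eqref{veq} gives
$$
w_\pm''+\Big(2w_\pm+\frac{2\lambda}x-x\Big)w_\pm'
=\Big(1-\theta+\frac{2\lambda}{x^2}\Big)w_\pm-2\lambda\,\frac{1-e^{\mp D}}{x^3}\pm\lambda\,\frac{e^{\mp D}D'}{x^2}.
$$
We multiply this by $Pe^{\pm D}w_\pm=\mu e^{2v_\pm}w_\pm$ and add the two equations. With $Z=\sum_\pm e^{\pm D}\big((w_\pm')^2+(1-\theta)w_\pm^2\big)$, the result is
\begin{equation}\label{W1}
\frac{x^4W_1'}{P}=x^4Z+4\lambda\big[C(\alpha^2+\beta^2)+2S\alpha\beta-(C-1)\beta-S\alpha+\alpha^2\big].
\end{equation}
Subtracting the two equations \eqref{veq} gives $(PD')'=P(2\lambda S/x^2-\theta D)$. Since $US=C-1$, the terms containing $\lambda$ cancel in $W_2'$, and
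\begin{equation}\label{W2}
\frac{x^4W_2'}{P}=(C-1)(2\beta-3)+(2S+4U)\alpha-\frac{4\alpha^2}{C+1}-x^2U(S-\theta D).
\end{equation}
From \eqref{W1} and \eqref{W2} we obtain
$$
\frac{x^4W'}P=x^4Z+2\lambda x^2U(S-\theta D)+2\lambda Y,
$$
where
$$
Y=2C\beta^2+4\beta(S\alpha-C+1)+\Big(2C+2+\frac4{C+1}\Big)\alpha^2-4(S+U)\alpha+3(C-1).
$$
Completing the square in $\beta$ leads to
$$
Y=\frac2C\,(C\beta+S\alpha-C+1)^2+\frac{2(C^2+4C+1)\alpha^2-4(2C+1)S\alpha+(C+2)S^2}{C(C+1)} .
$$
The last numerator is a nonnegative quadratic form in $(\alpha,S)$, because
$$
(C^2+4C+1)(C+2)-2(2C+1)^2=C(C-1)^2\ge0 .
$$
Also $U(S-\theta D)\ge0$, as both factors have the sign of $D$. Hence $W'\ge PZ\ge0$.

We now look at the endpoints. Since $w_\pm(R)=0$, we have $W(R)=-2\lambda P(C-1)/R^3\le0$. As $x\to0^+$, the functions $w_\pm$ converge and $D/x-D'\to0$, by Lemma~\ref{lem:ext}. Moreover $w_\pm(0^+)=\pm D'(0^+)/2$, so \eqref{veq} shows that $xw_\pm'\to0$. Thus both $W_1$ and $W_2=PU(S-xD')/x^3$ are $o(x^{2\lambda-1})$, and $W(0^+)=0$.

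It follows that $Z\equiv0$. Since $\theta<1$, this means $w_\pm\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:LS}]
By Lemmas~\ref{lem:ext} and \ref{lem:const} the minimum of $\Lambda$ is $0$. By homogeneity, $\theta\Ent_R(f^2)\le2\E_R(f,f)$ for all $f\in\mathcal H$. It remains to let $\theta\uparrow1$ and $R\to\infty$.
\end{proof}

\section{Norm estimates}\label{sec:norm}

We begin with three lemmas needed for Proposition~\ref{pro:diag}. Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the Pauli matrices, and put $[w]=\sum_jw_j\Sigma_j$ for $w\in\C^3$. Then $[w]^2=(w\cdot w)I$. For real $w$ the matrix $[w]$ is Hermitian with eigenvalues $\pm|w|$. For every $O\in SO(3)$ there is a unitary matrix $V$ such that $[Ow]=V[w]V^*$ for all $w\in\C^3$.

If $g(x)=a(x^2)+x\,b(x^2)$ is the decomposition of a polynomial into its even and odd parts, then
$$
g([w])=a(w\cdot w)I+b(w\cdot w)[w].
$$
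On functions of three variables we consider the operator
\begin{equation}\label{defD}
\D=\sum_{j=1}^3m_j\partial_j^2,\qquad (m_1,m_2,m_3)=(1,1,2\lambda-1).
\end{equation}
Its coefficients are nonnegative because $\lambda\ge1/2$.

\begin{lem}\label{lem:lift}
If $g$ is a polynomial, then $\D\{g([w])\}=(T^2g)([w])$ at all $w\in\C^3$ with $w_3=0$.
\end{lem}

\begin{proof}
Let $\mathcal B_\nu=4\xi\partial_\xi^2+(4\nu+2)\partial_\xi$ be the Bessel operator $\partial_x^2+2\nu x^{-1}\partial_x$ written in the variable $\xi=x^2$. Then
$$
T^2g(x)=(\mathcal B_\lambda a)(x^2)+x\,(\mathcal B_{\lambda+1}b)(x^2).
$$
At points with $w_3=0$ the chain rule gives $\D\{a(w\cdot w)\}=(\mathcal B_\lambda a)(w\cdot w)$ and
$$
\D\{b(w\cdot w)[w]\}=(\mathcal B_\lambda b+4b')(w\cdot w)\,[w]=(\mathcal B_{\lambda+1}b)(w\cdot w)\,[w].\qedhere
$$
\end{proof}

Let $\Omega_\lambda$ be the probability measure on $[-1,1]$ proportional to $(1-s^2)^{\lambda-1}ds$, and let $e(s)=(s,\sqrt{1-s^2},0)$. For a function $\Psi(u,v)$ on $\R^3\times\R^3$ and $t_1,t_2\ge0$ we define
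$$
\langle\Psi\rangle_{t_1,t_2}=\iiint\Psi\big(\sqrt{t_1}\,|x|\,e(s),\sqrt{t_2}\,|y|\,e(1)\big)\,d\Omega_\lambda(s)\,d\gamma_\lambda(x)\,d\gamma_\lambda(y).
$$
Observe that $|xe(s)+ye(1)|^2=x^2+y^2+2xys$ is the quantity entering the kernel representation in \cite{CS}.

\begin{lem}\label{lem:avg}
Let $\Psi$ be smooth, with all derivatives of at most polynomial growth. Assume that $\Psi(Ou,Ov)=\Psi(u,v)$ for $O\in SO(3)$. Then for $t_1,t_2>0$
$$
\partial_{t_1}\langle\Psi\rangle_{t_1,t_2}=\tfrac12\langle\D_u\Psi\rangle_{t_1,t_2},\qquad
\partial_{t_2}\langle\Psi\rangle_{t_1,t_2}=\tfrac12\langle\D_v\Psi\rangle_{t_1,t_2}.
$$
\end{lem}

\begin{proof}
Fix $v$ on the first coordinate axis. By polar coordinates, $u=\sqrt{t_1}|x|e(s)$ is distributed on the half-plane $\{u_2>0,\ u_3=0\}$ according to
$$
k_{t_1}(u)\,u_2^{2\lambda-1}du_1du_2,\qquad k_t(u)=c_\lambda\,t^{-\lambda-1/2}e^{-|u|^2/(2t)} .
$$
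We have $\partial_tk_t=\frac12Lk_t$, where $L=\partial_1^2+\partial_2^2+(2\lambda-1)u_2^{-1}\partial_2$ is formally symmetric with respect to $u_2^{2\lambda-1}du_1du_2$.

By invariance, $\Psi(u,v)$ depends on $u$ only through $u_1$ and $u_2^2+u_3^2$. Hence on the half-plane $u_2^{-1}\partial_2\Psi=\partial_3^2\Psi$, that is, $L\Psi=\D_u\Psi$. Both $\partial_2\Psi$ and $\partial_2k_t$ vanish at $u_2=0$, so integration by parts produces no boundary terms. This gives the first identity.

The half-turn about the bisector of $e(s)$ and $e(1)$ exchanges these two vectors and commutes with $\D$. So the second identity follows from the first, applied to $(u,v)\mapsto\Psi(v,u)$.
\end{proof}

For $\varepsilon>0$ and a complex $2\times2$ matrix $M$ put $\Phi_\varepsilon(M)=\tr(\varepsilon I+M^*M)^{p/2}$. We denote by $\Phi_\varepsilon'(M;H)$ and $\Phi_\varepsilon''(M;H)$ the first two derivatives at $t=0$ of the function $\R\ni t\mapsto\Phi_\varepsilon(M+tH)$.

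\begin{lem}\label{lem:hess}
If $p>2$ and $z\in E_{p,p}$, then $\Phi_\varepsilon''(M;zH)\le\Phi_\varepsilon''(M;H)$ for all $M$ and $H$.
\end{lem}

\begin{proof}
By the singular value decomposition we may assume that $M$ is diagonal, with entries $a_i\ge0$. Let $x_i=\varepsilon+a_i^2$. Let $c_{ij}$ and $d_{ij}$ be the divided differences of $x^{p/2-1}$ and $x^{p/2}$, respectively, at the points $x_i,x_j$ (derivatives when $x_i=x_j$). They are positive and symmetric in $i,j$. For $X=\operatorname{diag}(x_i)$ and small Hermitian $Y$ we have the standard expansion (see \cite[Chapter V]{Bh})
$$
\tr(X+Y)^{p/2}=\tr X^{p/2}+\frac p2\sum_jx_j^{p/2-1}Y_{jj}+\frac p4\sum_{i,j}c_{ij}|Y_{ij}|^2+o(\|Y\|^2).
$$
We apply it to $Y=t(wMH+\bar wH^*M)+t^2|w|^2H^*H$, where $w\in\C$. Since $x_j^{p/2-1}+a_i^2c_{ij}=d_{ij}-\varepsilon c_{ij}$, we find that $\Phi_\varepsilon''(M;wH)=p\big(A|w|^2+\re(A_0w^2)\big)$, where
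$$
A=\sum_{i,j}(d_{ij}-\varepsilon c_{ij})|H_{ij}|^2,\qquad A_0=\sum_{i,j}a_ia_jc_{ij}H_{ij}H_{ji}.
$$

Put $\kappa=(p-2)/p$. Writing $x_i/x_j=e^{4y}$ and using the convexity of $\sinh$ on $[0,\infty)$, we get
$$
\frac{\sqrt{x_ix_j}\,c_{ij}}{d_{ij}}=\frac{\sinh((p-2)y)}{\sinh(py)}\le\kappa ,
$$
with the obvious interpretation at $y=0$. As $\sqrt{x_ix_j}\ge a_ia_j+\varepsilon$ and $\kappa\le1$, this gives $a_ia_jc_{ij}\le\kappa(d_{ij}-\varepsilon c_{ij})$. Consequently $|A_0|\le\kappa A$. The condition $z\in E_{p,p}$ says that $\kappa|1-z^2|\le1-|z|^2$, and so
$$
A(1-|z|^2)+\re\big(A_0(1-z^2)\big)\ge0 .\qedhere
$$
\end{proof}

The next two lemmas prepare for Proposition~\ref{pro:off}. The first of them is the key to the case $p<q$. Its curve is obtained by keeping the complex number $B_r(z_rw)$ constant, for a suitable $w$.

\begin{lem}\label{lem:path}
Let $2<p<q<\infty$ and let $z$ satisfy \eqref{bdry}. There is a continuous curve $[p,q]\ni r\mapsto z_r\in\C\setminus\{0\}$, smooth on $(p,q]$, such that $z_p\in E_{p,p}$, $z_q=z$, and the numbers $\zeta_r=-z_r^{-1}\partial_rz_r$ satisfy
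\begin{equation}\label{zeta}
|2(r-2)\zeta_r-1|=2r\re\zeta_r-1,\qquad p<r\le q .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{bdry} there is $w$ with $|w|=1$ such that $(p-2-(q-2)z^2)w^2=-(p-q|z|^2)$. This means that $B_p(w)=B_q(zw)$. Call this number $B$, and note that $\re B\ge2$. For $r\ge p$ and real $\rho$ let
$$
\pi_r(\rho)=|B-r\rho|^2-(r-2)^2\rho^2=4(r-1)\rho^2-2r\rho\re B+|B|^2 .
$$
Then $\pi_p(1)=0$ and $\pi_q(|z|^2)=0$. Any real root $\rho$ of $\pi_r$ is positive. For such a root the number $\omega=(B-r\rho)/(r-2)$ satisfies
\begin{equation}\label{root}
|\omega|=\rho,\qquad r\rho+(r-2)\omega=B,\qquad\text{and hence}\qquad 2\rho\le\re B .
\end{equation}

The discriminant of $\pi_r$ has the sign of $\frac{r^2}{r-1}(\re B)^2-4|B|^2$. This expression is nonnegative at $r=p$ and strictly increasing for $r>2$. So $\pi_r$ has two distinct real roots when $r>p$. The smaller root $\rho_r$ is continuous on $[p,q]$ and smooth on $(p,q]$, and $\rho_p\le1$.

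We have $\partial_r\pi_r(\rho)=2\rho(2\rho-\re B)$. In particular $\pi_q(1)\le\pi_p(1)=0$, so the larger root of $\pi_q$ is at least $1$. Since $|z|^2\le p/q<1$, it follows that $\rho_q=|z|^2$. For $r>p$, applying \eqref{root} to the larger root gives $2\rho_r<\re B$. Thus both partial derivatives of $\pi$ are negative at $(r,\rho_r)$, and $\partial_r\rho_r<0$.

Let $\omega_r=(B-r\rho_r)/(r-2)$, so that $\omega_q=z^2w^2$. Define $z_r$ to be the continuous square root of $\omega_r/w^2$ with $z_q=z$. Then $|z_r|^2=\rho_r$, and therefore $\re\zeta_r>0$.

At $r=p$, \eqref{root} reads $p(1-|z_p|^2)=-(p-2)(1-z_p^2)w^2$. Together with $|z_p|\le1$ this gives $z_p\in E_{p,p}$.

Finally, differentiating $r\rho_r+(r-2)\omega_r=B$ yields
$$
\rho_r(1-2r\re\zeta_r)+\omega_r\big(1-2(r-2)\zeta_r\big)=0 .
$$
Hence $|1-2r\re\zeta_r|=|1-2(r-2)\zeta_r|$. On the other hand,
$$
1-2r\re\zeta_r<1-2(r-2)\re\zeta_r\le|1-2(r-2)\zeta_r| .
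$$
So $1-2r\re\zeta_r$ is negative, and \eqref{zeta} follows.
\end{proof}

\begin{lem}\label{lem:SV}
Let $r>2$ and let $\zeta\in\C$ satisfy $|2(r-2)\zeta-1|\le2r\re\zeta-1$. Then for every polynomial $F$
$$
\re\big(\zeta\,\E(F,|F|^{r-2}F)\big)\ge\frac2{r^2}\,\E\big(|F|^{r/2},|F|^{r/2}\big).
$$
\end{lem}

\begin{proof}
For every $v\in\C$ the assumption gives
$$
2\re(\zeta B_r(v))-2(\re v)^2=(2r\re\zeta-1)|v|^2+\re\big((2(r-2)\zeta-1)v^2\big)\ge0 .
$$
Let $\ell$ be a complex-valued $C^1$ function of a real variable. Where $\ell\ne0$, put $v=\ell'/\ell$. Then $\ell'\,\overline{(|\ell|^{r-2}\ell)'}=\frac12|\ell|^rB_r(v)$ and $(|\ell|^{r/2})'=\frac r2|\ell|^{r/2}\re v$. Therefore
\begin{equation}\label{local}
\re\Big(\zeta\,\ell'\,\overline{(|\ell|^{r-2}\ell)'}\Big)\ge\frac2{r^2}\Big((|\ell|^{r/2})'\Big)^2 .
\end{equation}
At the zeros of $\ell$ both sides vanish, since $r>2$.

The choice $\ell=F$ takes care of the first integral in \eqref{form}. For the second one, let $a,b\in\C$ and integrate \eqref{local} over $[0,1]$ with $\ell(t)=b+t(a-b)$. Since $\ell'$ is constant, the Cauchy-Schwarz inequality gives
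$$
\re\Big(\zeta\,(a-b)\overline{(|a|^{r-2}a-|b|^{r-2}b)}\Big)\ge\frac2{r^2}\big(|a|^{r/2}-|b|^{r/2}\big)^2 .
$$
We use this with $a=F(x)$ and $b=F(-x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:diag}]
Write $f=e^{-T^2/2}g$ with a polynomial $g$. For $\tau\in\C$ let $g_\tau=e^{-\tau T^2/2}g$ and $G_\tau(w)=g_\tau([w])$. Then $g_1=f$. Since $T^2$ is homogeneous of degree $-2$, we also have $g_{z^2}(zx)=z^Nf(x)$. By Lemma~\ref{lem:lift},
\begin{equation}\label{heat}
\partial_\tau G_\tau(w)=-\tfrac12\D G_\tau(w)\qquad\text{when }w_3=0 .
\end{equation}

For $0\le t\le1$ put $\tau(t)=tz^2+1-t$ and
$$
\Psi_t(u,v)=\Phi_\varepsilon\big(G_{\tau(t)}(zu+v)\big),\qquad J(t)=\langle\Psi_t\rangle_{t,1-t}.
$$
The function $\Phi_\varepsilon$ is unitarily invariant, so $\Psi_t$ satisfies the assumptions of Lemma~\ref{lem:avg}. Clearly $J$ is continuous on $[0,1]$. For real $v$ the matrix $f([v])$ is normal with eigenvalues $f(\pm|v|)$, and the same holds with $z^Nf$ in place of $f$. Hence
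$$
J(0)=2\int(\varepsilon+|f|^2)^{p/2}\,d\gamma_\lambda,\qquad
J(1)=2\int(\varepsilon+|z^Nf|^2)^{p/2}\,d\gamma_\lambda .
$$

Let $G$, $\partial_jG$ and $\D G$ stand for the values of $G_{\tau(t)}$ and its derivatives at $zu+v$. Since $G_\tau$ is holomorphic in $w$ and $\tau$, the chain rule and \eqref{heat} give, at points with $u_3=v_3=0$,
\begin{align*}
\D_u\Psi_t&=\Phi_\varepsilon'(G;z^2\D G)+\sum_jm_j\Phi_\varepsilon''(G;z\partial_jG),\\
\D_v\Psi_t&=\Phi_\varepsilon'(G;\D G)+\sum_jm_j\Phi_\varepsilon''(G;\partial_jG),\\
\partial_t\Psi_t&=-\tfrac12\Phi_\varepsilon'\big(G;(z^2-1)\D G\big).
\end{align*}
By Lemma~\ref{lem:avg}, $J'(t)=\langle\partial_t\Psi_t+\frac12\D_u\Psi_t-\frac12\D_v\Psi_t\rangle_{t,1-t}$ for $0<t<1$. The first order terms cancel, and we are left with
$$
J'(t)=\frac12\sum_{j=1}^3m_j\big\langle\Phi_\varepsilon''(G;z\partial_jG)-\Phi_\varepsilon''(G;\partial_jG)\big\rangle_{t,1-t}.
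$$
This is nonpositive by Lemma~\ref{lem:hess}, because $m_j\ge0$. So $J(1)\le J(0)$, and we let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:off}]
We may assume $f\ne0$. Take the curve from Lemma~\ref{lem:path} and set $F_r=z_r^Nf$. These are nonzero polynomials of a fixed degree, and $\partial_rF_r=-\zeta_rNF_r$. The function $r\mapsto\|F_r\|_r$ is continuous on $[p,q]$. For $p<r<q$, differentiation under the integral sign gives
$$
\|F_r\|_r^r\,\frac{d}{dr}\log\|F_r\|_r=\frac1{r^2}\Ent(|F_r|^r)-\re\big(\zeta_r\,\E(F_r,|F_r|^{r-2}F_r)\big).
$$
By \eqref{zeta} and Lemma~\ref{lem:SV}, the right-hand side is at most
$$
\frac1{r^2}\Big(\Ent(|F_r|^r)-2\E\big(|F_r|^{r/2},|F_r|^{r/2}\big)\Big).
$$
This is nonpositive by Proposition~\ref{pro:LS}, applied to the $C^1$ function $|F_r|^{r/2}$. Hence $\|z^Nf\|_q\le\|z_p^Nf\|_p$, and $z_*=z_p$ has the required properties.
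\end{proof}

\end{document}
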